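\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{definition}
\newtheorem{exam}[theo]{Example}
\numberwithin{equation}{section}

\newcommand{\Rr}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\proj}{\mathbb{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\ld}{\lambda}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

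\title{Finite-time blow-up in Moffatt's magnetic relaxation for 3D flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Abstract}
We prove that smooth solutions of Moffatt's magnetic relaxation equation with Darcy's law can blow up in three dimensions: without any forcing, the current becomes infinite in finite time along a closed magnetic line. In a periodic cylinder, this happens for data arbitrarily close in $C^\infty$ to the uniform field, whose 2D counterpart is stable. In $\Rr^3$ and in every smooth bounded domain of revolution, such data can be obtained from any compactly supported axisymmetric field by a H\"older-small modification inside a thin tube.

\tableofcontents

\section{Introduction}
A magnetohydrostatic equilibrium is a solution of
\begin{equation}\label{MHS}
\overline B\cdot\na\overline B+\na\overline p=0,\qquad \dv\overline B=0,
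\end{equation}
or equivalently a steady incompressible Euler flow. Developing an idea of Arnold (see \cite{AK}), Moffatt \cite{Mof85,Mof21} proposed to construct equilibria with prescribed topology by carrying an arbitrary field along a flow that lowers its energy. A standard family of such evolutions is
\begin{equation}\label{MREnu}
\p_tB+u\cdot\na B=B\cdot\na u,\qquad (-\Delta)^\nu u=B\cdot\na B+\na p,\qquad \dv u=\dv B=0.
\end{equation}
This paper concerns Darcy's law $\nu=0$. In a domain $D\subset\Rr^3$, the magnetic relaxation equation (MRE) is then
\begin{subequations}\label{MRE}
\begin{align}
\p_tB+u\cdot\na B&=B\cdot\na u&&\text{in }D,\label{MREa}\\
u&=B\cdot\na B+\na p&&\text{in }D,\label{MREb}\\
\dv u=\dv B&=0&&\text{in }D,\\
u\cdot n=B\cdot n&=0&&\text{on }\p D.
\end{align}
\end{subequations}
Smooth solutions transport their magnetic lines and satisfy $\frac12\frac{d}{dt}\|B\|_{L^2}^2=-\|u\|_{L^2}^2$. Moffatt's program therefore consists of two assertions: the solution exists for all time, and it converges to a solution of \eqref{MHS}. Singular currents are allowed in this picture, but only at $t=\infty$. We show that, for smooth solutions, the first assertion is false.

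Let us recall what is known. Brenier \cite{Bre} constructed global dissipative solutions of \eqref{MRE} in 2D. Beekie, Friedlander and Vicol \cite{BFV} proved that \eqref{MREnu} is locally well-posed in $H^s(\T^d)$, $s>1+\frac d2$, and globally well-posed when $\nu>1+\frac d2$; for the endpoint see \cite{BKS,Tan}. They left global existence open for the physical values $\nu=0$ and $\nu=1$. For $\nu=0$, they proved relaxation near the uniform field on $\T^2$, and they found global 3D solutions whose current grows as $t\to\infty$. Mohammadkhani and Nguyen \cite{MN} extended the 2D stability theorem to a class of non-constant shear flows in a channel. They also proved relaxation for a class of 2.5D solutions in cylinders, one example being the fields $(-x_2,x_1,g(x_1,x_2,t))$ over the unit disk. Topological obstructions to convergence were found in \cite{EP}, and relaxing solutions of the viscous non-resistive MHD equations were constructed in \cite{CL}. Blow-up for an effective equation derived from a different, one-dimensional model is studied in \cite{CSV}. We know of no earlier example of a smooth solution of \eqref{MRE} that breaks down in finite time.

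Our first result shows that the stability theory of \cite{BFV,MN} does not survive three-dimensional perturbations in a cylinder. Its precise form is Theorem \ref{theo:cyl}.

\begin{theo}[Informal version]\label{intro1}
Let $D$ be the periodic circular cylinder. Every $C^\infty$ neighborhood of the uniform field $e_3$ contains a datum for which the solution of \eqref{MRE} blows up in finite time. The field stays uniformly close to $e_3$, while $|\curl B|$ tends to infinity on a closed magnetic line. The same holds with $e_3$ replaced by any of the equilibria $(-ax_2,ax_1,b)$.
\end{theo}

The second result, stated precisely in Theorem \ref{theo:axi}, concerns compactly supported fields, which may have knotted magnetic lines and nonzero helicity.

\begin{theo}[Informal version]\label{intro2}
Let $D$ be $\Rr^3$ or a smooth bounded domain of revolution, and let $\overline B\in C_c^\infty(D)$ be axisymmetric and divergence-free. One can modify $\overline B$ in an arbitrarily thin tube around a magnetic axis, by an amount arbitrarily small in $C^\alpha$, $\alpha<1$, so that the new datum is smooth and its solution blows up in an arbitrarily short time.
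\end{theo}

The starting point is the following observation. If $R$ generates a rotation or a screw motion and $B=gR$ with $R\cdot\na g=0$, then \eqref{MRE} reduces exactly to an incompressible porous media (IPM) equation for $g^2$, in which the curvature of the magnetic lines acts as gravity. Both the analogy with gravity \cite{Kad} and the ansatz for rotations (see e.g.\ \cite{Lei}) are classical in MHD. Screw motions of large pitch bring the reduction arbitrarily close to the uniform field.

For IPM with a smooth source, blow-up was proved by C\'ordoba and Mart\'inez-Zoroa \cite{CMZ} through a cascade of oscillatory layers; see also \cite{ABC}. Following the construction \cite{OAI} for the Euler equations (see \cite{ZheE}), which relies on a one-sided bound for the pressure Hessian, Zheng \cite{Zhe} and Dai \cite{Dai} removed the source on $\T^2$. The growth mechanism used below comes from these works. In particular, nearly vertical layers with a gain exponential in the inverse tilt, the identity \eqref{logE}, and asymmetric profiles that preserve the Hessian bound all appear in \cite{Zhe}.

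Those theorems do not apply to \eqref{MRE}. Gravity is not constant here, and the domain may have walls. More seriously, outside the class $B=gR$ the equation is parabolic along magnetic lines and cannot be solved backward in time. We therefore give a self-contained construction. We prescribe one explicit singular state at the blow-up time and solve the nonlinear scalar equation backward from it. The Hessian bound yields polynomial estimates in all Sobolev norms (Proposition \ref{prop:lin}), and these show that the singular state becomes smooth instantly. The same state works for every symmetric drift in a given bounded set (Theorem \ref{theo:scalar}). This uniformity lets us couple the core, solved backward, to the irreversible exterior field, solved forward, by a fixed point argument.

The method needs a continuous symmetry with curved orbits. It does not decide global regularity on $\T^3$, in two dimensions, or for $\nu>0$, and we do not claim that the blow-up is stable.

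\section{Screw pinches in the periodic cylinder}\label{sec:2}
Let $\T=\Rr/2\pi\mathbb Z$ and let $\Omega\subset\Rr^2$ be the unit disk. We set
\[
R=(-x_2,x_1,h),\qquad F=(x_1,x_2,0)=-R\cdot\na R.
\]
Since the construction will be used again in Section \ref{sec:3}, we carry it out in both of the following settings:
\begin{itemize}
\item[(D1)] $D=\Omega\times\T$ and $h\in\mathbb Q$;
\item[(D2)] $D$ is $\Rr^3$ or a smooth bounded domain invariant under rotations about the $x_3$-axis, and $h=0$.
\end{itemize}
The flow of $R$ consists of isometries of $D$, and its orbits are closed. A set, function or vector field invariant under this flow is called \emph{symmetric}. We write $H^\infty=\bigcap_mH^m(D)$, and $C^m$, $C^\alpha$ for the usual spaces of bounded functions on $\overline D$. The Leray projection $\proj$ is the orthogonal projection in $L^2(D)$ onto divergence-free fields tangent to $\p D$. It is bounded on each $H^m$ and preserves symmetry. Darcy's law reads $u=\proj(B\cdot\na B)$.

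\begin{defi}\label{def:blow}
A solution of \eqref{MRE} \emph{blows up at time $T<\infty$ along the closed curve $\Gamma\subset D$} if the following hold.
\begin{itemize}
\item[(i)] $B,u\in C([0,T);H^\infty)\cap C([0,T];C^\alpha)$ for all $\alpha<1$, and $B(T)$ is smooth outside $\Gamma$.
\item[(ii)] There are closed magnetic lines $\Gamma_t$ of $B(t)$, carried by $u$ and converging to $\Gamma$ as $t\to T$, such that $J(t)=\min_{\Gamma_t}|\curl B(t)|$ satisfies
\[
\lim_{t\to T}J(t)=\infty,\qquad \int_0^TJ(t)\,dt=\infty.
\]
\end{itemize}
\end{defi}

The main result of this section is the following.

\begin{theo}\label{theo:cyl}
Let $D=\Omega\times\T$ and $\overline B=(-ax_2,ax_1,b)$ with $a,b\in\Rr$. For all $m\in\mathbb N$, $\alpha\in(0,1)$ and $\eps>0$, there is a solution of \eqref{MRE} which blows up along a closed curve at a finite time $T_*$ and satisfies
\[
\|B(0)-\overline B\|_{C^m}\le\eps,\qquad \sup_{0\le t\le T_*}\|B(t)-\overline B\|_{C^\alpha}\le\eps.
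\]
\end{theo}

\subsection{Uniqueness and reduction to a scalar equation}
The first lemma, with $v_1=v_2=0$, shows that the data we construct admit no other regular solution.

\begin{lemm}[$L^2$ stability]\label{lemm:unique}
For $i=1,2$, let $B_i=\proj B_i\in C([0,T];H^4)$ solve \eqref{MREa} with velocity $u_i=\proj(B_i\cdot\na B_i)+v_i$, where $v_i=\proj v_i\in C([0,T];H^3)$. Then
\[
\frac d{dt}\|B_1-B_2\|_{L^2}^2\le C\big(\|\na u_2\|_{L^\infty}+\|\na B_2\|_{L^\infty}^2\big)\|B_1-B_2\|_{L^2}^2+C\|v_1-v_2\|_{L^2}^2.
\]
\end{lemm}
\begin{proof}
For $b=B_1-B_2$ and $z=u_1-u_2$ we have
\begin{align*}
\frac12\frac d{dt}\|b\|_{L^2}^2&=\int_Db\cdot(B_1\cdot\na z+b\cdot\na u_2-z\cdot\na B_2),\\
\|z\|_{L^2}^2&=\int_Dz\cdot(B_1\cdot\na b+b\cdot\na B_2+v_1-v_2).
\end{align*}
The terms containing $B_1$ cancel in the sum, and Young's inequality finishes the proof.
\end{proof}

\begin{lemm}[Reduction]\label{lemm:red}
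Let the function $g$ and the vector field $u$ be symmetric, and let $B=gR$. Then $\dv B=0$, $B\cdot n=0$ on $\p D$, and
\begin{gather*}
B\cdot\na B=-g^2F,\qquad \p_tB+u\cdot\na B-B\cdot\na u=(\p_tg+u\cdot\na g)R,\\
|\curl B-2ge_3|=|R||\na g|.
\end{gather*}
\end{lemm}
\begin{proof}
Symmetry means that $R\cdot\na g=0$ and $R\cdot\na u=u\cdot\na R$. Moreover, $R$ is divergence-free and tangent to $\p D$, and $\curl R=2e_3$. The claims follow from the product rule.
\end{proof}

Thus $g^2$ is transported by $-\proj(g^2F)$. Reversing time and allowing a given drift $w$, we are led to
\begin{equation}\label{S}
\p_t\rho+u\cdot\na\rho=0,\qquad u=w+\cT\rho,\qquad \cT\rho:=\proj(\rho F).
\end{equation}
Fix an orbit $\Gamma\subset D$ of $R$ at distance $r_*>0$ from the axis, a symmetric open set $U$ with $\Gamma\subset U\Subset D$, and positive numbers $(L_m)_{m\ge0}$. We call $w\in C([0,T];H^\infty)$ \emph{admissible} if it is symmetric, $\proj w=w$, and $\|w(t)\|_{H^m}\le L_m$ for all $m$ and $t$.

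\begin{theo}[Instant smoothing]\label{theo:scalar}
There is $T_1\in(0,1]$ with the following property. For all $T\in(0,T_1]$, $\alpha_0\in(0,1)$ and $\eps>0$, there is a function $\rho^{\rm in}$, smooth outside $\Gamma$, such that for every admissible $w$ the problem \eqref{S} has a symmetric solution $\rho=\rho[w]$ with $\rho(0)=\rho^{\rm in}$ satisfying:
\begin{itemize}
\item[(i)] $\rho,u\in C((0,T];H^\infty)$, and $\supp\rho(t)\subset U$ for all $t$.
\item[(ii)] $\rho,u\in C([0,T];C^\alpha)$ for all $\alpha<1$, and $\|\rho(t)\|_{C^{\alpha_0}}+\|(u-w)(t)\|_{C^{\alpha_0}}\le\eps$ for all $t$.
\item[(iii)] Along a trajectory $x(t)$ of $u$ with $x(0)\in\Gamma$,
\[
\lim_{t\to0}|\na\rho(t,x(t))|=\infty,\qquad\int_0^T|\na\rho(t,x(t))|\,dt=\infty.
\]
\item[(iv)] The map $w\mapsto\rho[w]$ is continuous from the admissible drifts, with the norm of $C([0,T];L^2)$, to $C([0,T];C^0)$.
\end{itemize}
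\end{theo}

The next two subsections prove Theorem \ref{theo:scalar}. There we replace $F$ by a symmetric field in $C_c^\infty(D)$ that agrees with it on $U$; by (i), this does not change the statement. Then $\cT$ is bounded on each $H^m$. The constants $C,C_m,C_{N,m},\dots$ depend only on $D,h,\Gamma,U,(L_m)$ and their subscripts. They will often appear as exponents.

The usual energy estimate for \eqref{S} is
\[
\frac d{dt}\|\rho\|_{H^m}\le C_m(1+\|\rho\|_{H^3})\|\rho\|_{H^m},\qquad m\ge3.
\]
Hence each datum in $C_c^\infty(D)$ has a unique local solution in $H^\infty$, which continues as long as its $H^4$ norm is bounded. By uniqueness, symmetric data have symmetric solutions.

\subsection{Estimates for the linearized operator}
We use the conventions $(\na u)\xi=\xi\cdot\na u$ and $(a\otimes b)\xi=(b\cdot\xi)a$. For a smooth solution of \eqref{S}, let $X_t$ be the flow of $u$, and set
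\[
D_t=\p_t+u\cdot\na,\qquad \cL\sigma=D_t\sigma+\cT\sigma\cdot\na\rho,\qquad H=F\otimes\na\rho-\na u.
\]
If we write $\cT\rho=\rho F-\na p$, then $H=\na^2p-\rho\na F-\na w$, so $H$ is the pressure Hessian up to bounded terms. Inequalities for $H$ are understood in the sense of quadratic forms. We fix $K$ such that $K\ge1+\|\na w\|_{L^\infty}$ for all admissible $w$.

\begin{lemm}[Commutator estimate]\label{lemm:comm}
If $\psi\in C_c^\infty(D)$, $V\in H^\infty$ and $|\alpha|=m\ge1$, then
\[
\|\psi\,\p^\alpha\proj V-\proj(\psi\,\p^\alpha V)\|_{L^2}\le C_m\|\na\psi\|_{L^\infty}\|V\|_{H^{m-1}}.
\]
\end{lemm}
\begin{proof}
Write $\p^\alpha=\p_i\p^\beta$ and $\p^\beta V=a+\na q$, where $a=\p^\beta\proj V$. The field $\p_i(\psi a)-(a\cdot\na\psi)e_i$ is divergence-free and compactly supported, so $\proj$ fixes it. Also $\proj\na(\psi\p_iq)=0$. The expression to be estimated therefore equals
\[
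(\mathrm{Id}-\proj)\big((a\cdot\na\psi)e_i-(\p_i\psi)a\big)+\proj(\p_iq\,\na\psi).\qedhere
\]
\end{proof}

The point of the next proposition is that no exponential of $\int\|\na u\|_{L^\infty}dt$ occurs in it.

\begin{prop}[Polynomial estimates]\label{prop:lin}
Let $\rho\in C([0,T'];H^\infty)$, $T'\le1$, solve \eqref{S} with $w$ admissible, $\supp\rho(0)\subset U$ and $H\ge-K$. Set $M_m=2+\sup_t\|\rho(t)\|_{H^m}$. For all $m\ge0$,
\begin{gather}
\|\na X_t\|_{C^m}+\|\na X_t^{-1}\|_{C^m}\le M_{m+3}^{C_m},\label{est:X}\\
M_m\le\big(M_4+\|\rho(0)\|_{H^m}\big)^{C_m}.\label{est:M}
\end{gather}
For every $\sigma\in C^1([0,T'];H^\infty)$,
\begin{equation}\label{est:L2}
\sup_t\|\sigma\|_{L^2}\le C\big(1+\sup_t\|\na\rho\|_{L^\infty}\big)\big(\|\sigma(0)\|_{L^2}+\sup_t\|\cL\sigma\|_{L^2}\big).
\end{equation}
If moreover $\sigma(0)=0$ and $\supp\sigma(t)\subset X_t(U)$, then
\begin{equation}\label{est:Hm}
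\sup_t\|\sigma\|_{H^m}\le M_{m+4}^{C_m}\sup_t\|\cL\sigma\|_{H^m}.
\end{equation}
\end{prop}
\begin{proof}
\emph{Proof of \eqref{est:X}.} Along a trajectory, $Z=\p_iX_t$ satisfies
\[
\dot Z=(\na u)Z=(Z\cdot\na\rho)F-HZ,
\]
and $Z\cdot\na\rho=\p_i\rho(0)$ is constant in time. Since $H\ge-K$, we get $|Z|\le C(1+\|\na\rho(0)\|_{L^\infty})$. As $\det\na X_t=1$, this proves the case $m=0$. A derivative $\p^\alpha X_t$ with $|\alpha|=m+1$ solves the equation $\dot Z=(\na u)Z$ with a source. The source is a polynomial in derivatives of $u$ of order at most $m+1$ and derivatives of $X_t$ of order between $1$ and $m$. The propagator is $\na X_t(\na X_s)^{-1}$, which has just been bounded. Duhamel's formula, the embedding $H^{m+3}\subset C^{m+1}$ and induction give the bound for $X_t$. The chain rule then gives it for $X_t^{-1}$.

\emph{Proof of \eqref{est:L2}.} Define the displacement $\xi$ by
\[
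D_t\xi=(\na u)\xi+\cT\sigma,\qquad\xi(0)=0.
\]
Then $\xi(t)$ is the integral over $s\in[0,t]$ of the push-forwards of $\cT\sigma(s)$ by the volume-preserving diffeomorphisms $X_t\circ X_s^{-1}$ of $\overline D$. Hence $\proj\xi=\xi$. Since $D_t\na\rho=-(\na u)^T\na\rho$, the function $\sigma'=\sigma+\xi\cdot\na\rho$ satisfies $D_t\sigma'=\cL\sigma$. Therefore
\[
\|\sigma'(t)\|_{L^2}\le\|\sigma(0)\|_{L^2}+\sup_t\|\cL\sigma\|_{L^2}.
\]
On the other hand,
\[
\frac12\frac d{dt}\|\xi\|_{L^2}^2=\int_D\xi\cdot(\na u)\xi+\int_D\sigma F\cdot\xi=-\int_D\xi\cdot H\xi+\int_D\sigma'F\cdot\xi.
\]
Thus $\|\xi\|_{L^2}\le C\sup_t\|\sigma'\|_{L^2}$, and \eqref{est:L2} follows from $\sigma=\sigma'-\xi\cdot\na\rho$.

\emph{Proof of \eqref{est:Hm}.} Fix $\zeta\in C_c^\infty(D)$ equal to $1$ on $U$, and let $Z_i=(\zeta\,\p_iX_t)\circ X_t^{-1}$. Then $D_tZ_i=(\na u)Z_i$ and $\|Z_i\|_{C^1}\le M_4^C$. For $I=(i_1,\dots,i_m)$, let
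\[
\na_If=\na^mf[Z_{i_1},\dots,Z_{i_m}].
\]
By \eqref{est:X},
\begin{equation}\label{equiv}
|\na^mf|\le M_4^{C_m}\max_I|\na_If|\quad\text{on }X_t(U).
\end{equation}
When we commute $D_t$ with $\na_I$, the terms with exactly one derivative on $u$ cancel against those containing $D_tZ_i$. Hence
\begin{equation}\label{commDt}
D_t\na_If=\na_ID_tf+\sum_{j=2}^mQ_j(f),\qquad|Q_j(f)|\le M_4^{C_m}|\na^ju||\na^{m+1-j}f|,
\end{equation}
and $Q_m(f)=-\na_Iu\cdot\na f$ when $m\ge2$. Lemma \ref{lemm:comm} and the Leibniz rule give
\begin{equation}\label{commT}
\|\na_I\cT f-\cT\na_If\|_{L^2}\le M_4^{C_m}\|f\|_{H^{m-1}}.
\end{equation}
It follows that
\[
\|\cL\na_I\sigma-\na_I\cL\sigma\|_{L^2}\le M_{m+4}^{C_m}\|\sigma\|_{H^{m-1}}.
\]
Applying \eqref{est:L2} to $\na_I\sigma$ and using \eqref{equiv}, we obtain \eqref{est:Hm} by induction on $m$.

\emph{Proof of \eqref{est:M}.} We may assume $m\ge5$. Taking $f=\rho$ in \eqref{commDt} yields
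\[
\cL\na_I\rho=\big(\cT\na_I\rho-\na_I\cT\rho-\na_Iw\big)\cdot\na\rho+\sum_{j=2}^{m-1}Q_j(\rho).
\]
In $Q_2$ and $Q_{m-1}$, one factor has order $2$ and is bounded in $L^\infty$ by $CM_4$, and the other has order $m-1$. In the remaining $Q_j$ both factors have order at most $m-2$, and we use $H^1\subset L^4$. Together with \eqref{commT}, this gives $\|\cL\na_I\rho\|_{L^2}\le M_{m-1}^{C_m}$. By \eqref{est:L2} and \eqref{equiv},
\[
M_m\le(M_{m-1}+\|\rho(0)\|_{H^m})^{C_m},
\]
and \eqref{est:M} follows by induction.
\end{proof}

In Lagrangian variables, $\cL\sigma=Y$ is a linear ODE in each $H^m$. For $Y\in C([0,T'];H^\infty)$ it therefore has a unique solution with $\sigma(0)=0$. This solution is supported in $X_t(U)$ whenever $Y$ is, because $\na\rho$ is supported there.

\subsection{Proof of Theorem \ref{theo:scalar}}
\subsubsection{The singular datum and the induction}
Let $(r,\phi,x_3)$ be cylindrical coordinates. Since $h$ is rational, $x_3-h\phi$ is defined modulo a discrete subgroup of $\Rr$, and it is constant on $\Gamma$. After shrinking $U$, we can therefore define smooth symmetric functions near $\overline U$ by
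\[
y_1=r-r_*,\qquad y_2=\frac{x_3-h\phi-\mathrm{const}}{\sqrt{1+h^2/r_*^2}},
\]
in such a way that $|y|$ is comparable to the distance to $\Gamma$. Their gradients are orthogonal and nonzero on $\overline U$, and have length one on $\Gamma$. Fix $x_*\in\Gamma$, and note that $F(x_*)=r_*\na y_1(x_*)$.

We choose $T_1\le1$ so small that the following two conditions hold for every admissible $w$:
\begin{itemize}
\item[(T1)] $T_1(1+\|w\|_{L^\infty})\le\frac12\dist(\Gamma,\p U)$.
\item[(T2)] Along the trajectory of $w$ from $x_*$, each solution of $\dot k=-(\na w)^Tk$ with $|k(0)-\na y_1(x_*)|\le\frac1{10}$ satisfies $F\cdot k\ge\frac12r_*|k|$ for $t\le T_1$.
\end{itemize}
Let $T\le T_1$. Starting from a large number $\ld_0$, define for $n\ge1$
\[
\log G_n=(\log\ld_{n-1})^2,\qquad\log\ld_n=(\log G_n)^2,\qquad\delta_n=G_n^{-1/10},\qquad\tau_n=\frac2{r_*G_n\delta_n^2}.
\]
The $n$th layer will have gradient $G_n$, frequency $\ld_n$ and tilt $\delta_n$, and it will damp the next layer within time $\tau_n$. Note that $\log\ld_n=(\log G_{n-1})^8$ for $n\ge2$. Hence, for any fixed $C,c>0$,
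\begin{equation}\label{scales}
\ld_{n-1}^C\le G_n^c,\qquad G_n^C\le\ld_n^c,\qquad\ld_n^C\le e^{c/\delta_{n-1}}\quad(\text{the last for }n\ge2)
\end{equation}
as soon as $\ld_{n-1}$ exceeds a threshold depending only on $C$ and $c$. The induction uses \eqref{scales} for finitely many pairs $(C,c)$, independent of $n$, so a single choice of $\ld_0$ will suffice.

Fix an even $\chi_*\in C_c^\infty((-1,1);[0,1])$ equal to $1$ on $[-\frac12,\frac12]$. Let $f_n$ be the odd $2\pi$-periodic function with
\[
f_n'(\theta)=\frac{\chi_*(G_n^2\theta)-c_n}{1-c_n}\quad\text{for }|\theta|\le\pi,\qquad c_n=\frac1{2\pi}\int_{-\pi}^\pi\chi_*(G_n^2\theta)\,d\theta.
\]
Then
\begin{equation}\label{profile}
f_n'(0)=1,\qquad-G_n^{-2}\le f_n'\le1,\qquad\|f_n\|_{C^m}\le G_n^{C_m}.
\end{equation}
We set $\Phi_n=y_1\cos\delta_n+y_2\sin\delta_n$ and
\begin{equation}\label{datum}
\omega_n=\frac{G_n}{\ld_n}\chi_*(G_n|y|)f_n(\ld_n\Phi_n),\qquad\rho^{\rm in}=\sum_{n\ge1}\omega_n.
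\end{equation}
The sum is locally finite outside $\Gamma$ and does not depend on $w$. We also need the orthonormal vectors
\[
d_n=\na\Phi_n(x_*),\qquad d_n'=\sin\delta_n\na y_1(x_*)-\cos\delta_n\na y_2(x_*),
\]
in terms of which $F(x_*)=r_*(\cos\delta_n\,d_n+\sin\delta_n\,d_n')$.

Let $\rho_n$ be the solution of \eqref{S} with datum $\omega_1+\dots+\omega_n$, so that $\rho_0=0$. Denote by $u_n,H_n,\cL_n,X^n_t$ the associated objects, and let $x^n(t)=X^n_t(x_*)$.

\begin{prop}\label{prop:ind}
If $\ld_0$ is large enough, then for all $n\ge0$ and all admissible $w$, the solution $\rho_n$ exists on $[0,T]$ and satisfies
\begin{equation}\label{I1}
H_n\ge-K+2^{-n},\qquad\|\rho_n\|_{H^4}\le\ld_n^4,\qquad\|u_n-w\|_{L^\infty}\le1-2^{-n}.
\end{equation}
If $n\ge1$ and $t\le2\tau_n$, then at the point $(t,x^n(t))$ we have
\begin{equation}\label{I2}
|\na\rho_n-G_nd_n|+|\na u_n-r_*G_n\sin\delta_n\,d_n'\otimes d_n|+|H_n-r_*G_n\cos\delta_n\,d_n\otimes d_n|\le G_n^{1/2}.
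\end{equation}
\end{prop}

We take $\ld_0$ so large that $2\tau_1\le T$. Since $\|\rho_n(0)\|_{H^m}\le\ld_n^{C_m}$, Proposition \ref{prop:lin} shows that on any interval $[0,T']$ where \eqref{I1} holds,
\begin{equation}\label{poly}
\|\rho_n\|_{H^m}+\|u_n\|_{H^m}+\|\na X^n_t\|_{C^m}+\|\na(X^n_t)^{-1}\|_{C^m}\le\ld_n^{C_m}\qquad\forall m\ge0.
\end{equation}
The exponents $C_m$ do not depend on $n$ or $\ld_0$.

The case $n=0$ of Proposition \ref{prop:ind} holds by the choice of $K$. Let $n\ge1$ and assume the proposition for $n-1$. Until the end of Section \ref{sec:boot}, the symbols $\rho,u,H,\cL,X_t,D_t$ refer to the solution with index $n-1$, while $G=G_n$, $\ld=\ld_n$ and $f=f_n$.

\subsubsection{Decay of the new layer}
On $X_t(U)$ we define
\begin{gather*}
\chi=\chi_*(G|y|)\circ X_t^{-1},\qquad\Phi=\Phi_n\circ X_t^{-1},\qquad k=\na\Phi,\qquad\hat k=k/|k|,\\
P_k=\mathrm{Id}-\hat k\otimes\hat k,\qquad\gamma=P_kF\cdot\na\rho.
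\end{gather*}
Let $W$ solve $D_tW=-\gamma W$ with $W(0)=1$, and let $E=W|k|$. These will be the factors by which the amplitude and the gradient of the new layer change in time. By \eqref{poly},
\begin{equation}\label{coeff}
\|k\|_{C^m(X_t(U))}+\|\,|k|^{-1}\|_{C^m(X_t(U))}+\|\log W\|_{C^m(X_t(U))}\le\ld_{n-1}^{C_m}.
\end{equation}
Since $D_tk=-(\na u)^Tk$ and $\tr\na u=0$, we have
\begin{equation}\label{logk}
D_t\log|k|=\tr(P_k\na u)=P_kF\cdot\na\rho-\tr(P_kH).
\end{equation}
Consequently,
\begin{equation}\label{logE}
D_t\log E=-\tr(P_kH)\le2K.
\end{equation}

\begin{lemm}\label{lemm:turn}
On $\supp\chi$ we have $E\le C$. If $n=1$, then $F\cdot k\ge0$ on $\supp\chi$. If $n\ge2$, there is $t_*\le\tau_{n-1}$ such that, on $\supp\chi$,
\[
F\cdot k\ge0\quad\text{for }t\le t_*,\qquad E\le Ce^{-1/(6\delta_{n-1})}\quad\text{for }t\ge t_*.
\]
\end{lemm}
\begin{proof}
The first claim follows from \eqref{logE}. The functions $\log E$ and $F\cdot\hat k$, composed with $X_t$, are symmetric and have gradients at most $\ld_{n-1}^C$. The support of $\chi(0)$ lies within $C/G$ of $\Gamma$, and $\ld_{n-1}^C/G$ is small by \eqref{scales}. It thus suffices to prove the other claims along $x^{n-1}(t)$, with $F\cdot\hat k\ge r_*/2$ in place of $F\cdot k\ge0$. For $n=1$ this is (T2).

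Let $n\ge2$. Write $\delta,d,d'$ for $\delta_{n-1},d_{n-1},d'_{n-1}$, and set
\[
S=r_*G_{n-1}\sin\delta,\qquad\beta=\delta-\delta_n,\qquad t_*=\frac{\cot\beta-1}S.
\]
Since $\delta$ and $\delta_n/\delta$ are small, $S^{-1}\le t_*\le\tau_{n-1}$. By \eqref{I2} for $n-1$, on $[0,t_*]$ we have
\[
\dot k=-S(d'\cdot k)d+O(G_{n-1}^{1/2}|k|),\qquad k(0)=d_n=\cos\beta\,d+\sin\beta\,d'.
\]
Without the error term, the solution is
\[
k^0(t)=\sin\beta\,\big((\cot\beta-St)d+d'\big),\qquad\sin\beta\le|k^0|\le1,
\]
and the propagator has norm at most $1+St_*\le2/\delta$. Duhamel's formula gives
\[
\sup_{[0,t_*]}|k-k^0|\le C\delta^{-1}G_{n-1}^{1/2}\tau_{n-1}\sup_{[0,t_*]}|k|\le C\delta^2\sup_{[0,t_*]}|k|.
\]
Hence $|k-k^0|\le C\delta^2$, and the directions of $k$ and $k^0$ differ by $O(\delta)$.

On $[0,t_*]$ we have $\cot\beta-St\ge1$, so $\hat k\cdot d\ge2^{-1/2}-C\delta$. Since $|u|\le C$, we also have $|F-r_*d|\le C\delta$ along the trajectory on this interval. Therefore $F\cdot\hat k\ge r_*/2$ there.

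On $[t_*-S^{-1},t_*]$ we have $1\le\cot\beta-St\le2$, so $1-(\hat k\cdot d)^2\ge\frac15-C\delta$. By \eqref{I2}, $\tr(P_kH)\ge r_*G_{n-1}/6$ on this interval, and its integral over the interval is at least $1/(6\delta)$. At all other times $\tr(P_kH)\ge-2K$. Thus \eqref{logE} gives $E\le e^{2K-1/(6\delta)}$ for $t\ge t_*$.
\end{proof}

\subsubsection{Approximate solutions}
We use profiles $a(t,x,\theta)$, $\theta\in\T$, which will be evaluated at $\theta=\ld\Phi$. Let $\bar a$ be the mean of $a$ in $\theta$ and let $\tilde a=a-\bar a$. The operator $\p_\theta^{-1}$ acts on profiles of mean zero and returns profiles of mean zero. On profiles, $\na$, $\curl$ and $D_t$ are taken at fixed $\theta$.

We write $a\in\cM$ if $\sup_t\|a\|_{H^m(D\times\T)}\le G^{C_m}$ for all $m$. For profiles indexed by $j$, the exponents may depend on $j$, but never on $n$, $\ld_0$ or $w$. We write $a\in\cD$ if $a=Wa'$, where $a'\in\cM$ is supported in $\supp\chi$.

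By \eqref{coeff} and the bound $W=E/|k|\le G^C$, we have $\cD\subset\cM$. The class $\cD$ is stable under $\na$, $\p_\theta$, $\p_\theta^{-1}$, averaging in $\theta$, and multiplication by $F$, $k$, $|k|^{-1}$ or elements of $\cM$. Finally, if $Y\in\cD$, then the solution of $(D_t+\gamma)a=Y$, $a(0)=0$, belongs to $\cD$. Indeed, $D_t(a/W)=Y/W$, which we integrate along the flow using \eqref{poly}.

The differences $\sigma=\rho_n-\rho$ and $v=u_n-u$ must satisfy
\[
D_t\sigma+v\cdot\na(\rho+\sigma)=0,\qquad v=\cT\sigma,\qquad\sigma(0)=\omega_n.
\]
We approximate them by
\[
\sigma^N=\sum_{j=1}^N\ld^{-j}\sigma_j(t,x,\ld\Phi),\qquad v^N=\sum_{j=1}^N\ld^{-j}v_j(t,x,\ld\Phi).
\]
Given the $\sigma_j$, the $v_j$ are defined as follows. We let $\bar v_j=\cT\bar\sigma_j$, $A_1=0$, $q_1=0$, and
\begin{equation}\label{rec}
\begin{gathered}
V_j=\tilde\sigma_jF-\curl A_j-\na q_j,\qquad\tilde v_j=\curl A_j+P_kV_j,\\
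A_{j+1}=-|k|^{-2}\p_\theta^{-1}(k\times V_j),\qquad q_{j+1}=|k|^{-2}\p_\theta^{-1}(k\cdot V_j).
\end{gathered}
\end{equation}
These definitions imply
\begin{equation}\label{hodge}
\tilde v_j=\curl A_j+k\times\p_\theta A_{j+1},\qquad\tilde\sigma_jF=\tilde v_j+\na q_j+k\,\p_\theta q_{j+1}.
\end{equation}

\begin{lemm}\label{lemm:wkb}
There are profiles $\sigma_j$ with $\bar\sigma_j,\bar v_j\in\cM$ and $\tilde\sigma_j,\tilde v_j\in\cD$ such that
\[
\sigma_1=G\chi Wf(\theta),\qquad v_1=\sigma_1P_kF,\qquad\sigma^N(0)=\omega_n,
\]
and, for all $N\ge1$ and $m\ge0$,
\begin{equation}\label{Tv}
\|\cT\sigma^N-v^N\|_{H^m}\le\ld^{m-N-1}G^{C_{N,m}}.
\end{equation}
The residual $\mathcal E_N=D_t\sigma^N+\cT\sigma^N\cdot\na(\rho+\sigma^N)$ satisfies
\begin{equation}\label{resid}
\|\mathcal E_N\|_{L^2}\le\ld^{-N-1}G^{C_N}.
\end{equation}
\end{lemm}
\begin{proof}
The stated $\sigma_1$ lies in $\cD$ and has mean zero, and \eqref{rec} gives the stated $v_1$. In particular $k\cdot v_1=0$. Since $D_t\Phi=0$, the coefficient of $\ld^{-j}$ in $D_t\sigma^N+v^N\cdot\na(\rho+\sigma^N)$, for $j\le N$, is
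\begin{equation}\label{orderj}
D_t\sigma_j+v_j\cdot\na\rho+\sum_{i+l=j}v_i\cdot\na\sigma_l+\sum_{\substack{i+l=j+1\\ i\ge2}}(k\cdot v_i)\p_\theta\sigma_l,
\end{equation}
where all indices are at least $1$. For $j=1$ this is $(D_t+\gamma)\sigma_1=0$.

Let $j\ge2$, and suppose that $\sigma_1,\dots,\sigma_{j-1}$ have been constructed with supports in $X_t(U)$. By \eqref{rec}, they determine $A_j,q_j\in\cD$. They therefore also determine $\tilde v_j-\tilde\sigma_jP_kF\in\cD$ and $k\cdot\tilde v_j=k\cdot\curl A_j\in\cD$. Thus \eqref{orderj} vanishes if and only if
\[
\cL\bar\sigma_j+(D_t+\gamma)\tilde\sigma_j+(k\cdot\bar v_j)\p_\theta\sigma_1=Y_j,
\]
where $Y_j$ is known and supported in $X_t(U)$. Each term of $Y_j$ either is independent of $\theta$ and belongs to $\cM$, or has a factor in $\cD$. Hence $\bar Y_j\in\cM$ and $\tilde Y_j\in\cD$. We solve, in this order and with zero initial data,
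\[
\cL\bar\sigma_j=\bar Y_j,\qquad(D_t+\gamma)\tilde\sigma_j=\tilde Y_j-(k\cdot\bar v_j)\p_\theta\sigma_1.
\]
By \eqref{est:Hm} and \eqref{poly}, $\bar\sigma_j,\bar v_j\in\cM$. The right-hand side of the second equation belongs to $\cD$ and has mean zero, so the same is true of $\tilde\sigma_j$. This completes the construction.

For the estimates, evaluate all profiles at $\theta=\ld\Phi$, and set $A=\sum_{j\le N+1}\ld^{-j}A_j$ and $q=\sum_{j\le N+1}\ld^{-j}q_j$. By \eqref{hodge},
\[
\sum_{j\le N}\ld^{-j}\tilde v_j=\curl A+O(\ld^{m-N-1}G^{C_{N,m}}),\qquad\sum_{j\le N}\ld^{-j}\tilde\sigma_jF=\curl A+\na q+O(\ld^{m-N-1}G^{C_{N,m}})
\]
in $H^m$. Since $A$ and $q$ are compactly supported in $D$, we have $\proj(\curl A+\na q)=\curl A$. This proves \eqref{Tv}. The terms of $D_t\sigma^N+v^N\cdot\na(\rho+\sigma^N)$ that have not been cancelled are profiles in $\cM$ multiplied by $\ld^{-j}$ with $j\ge N+1$. Together with \eqref{Tv} and $\|\na(\rho+\sigma^N)\|_{L^\infty}\le G^{C_N}$, this gives \eqref{resid}.
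\end{proof}

\subsubsection{Closing the bootstrap}\label{sec:boot}
By \eqref{poly}, there are integers $p_m\ge2m+1$, independent of $n$ and $\ld_0$, such that
\begin{equation}\label{pm}
\|\rho_n\|_{H^{2m}}+\|\rho\|_{H^{2m}}\le\ld^{p_m-1}
\end{equation}
on any interval $[0,T']$ where \eqref{I1} holds. Set $\eta_N=\rho_n-\rho-\sigma^N$ and $N_0=p_4+7$. Note that $\eta_N(0)=0$. Let $[0,T']\subset[0,T]$ be an interval on which $\rho_n$ exists and
\begin{equation}\label{boot}
\|\eta_{N_0}\|_{H^4}\le\ld^{-2}.
\end{equation}

\emph{Step 1: \eqref{I1} holds on $[0,T']$.} By Lemma \ref{lemm:wkb} and \eqref{boot}, for $j=0,1$ we have
\begin{equation}\label{lead}
\|\rho_n-\rho-\ld^{-1}\sigma_1\|_{C^j}+\|u_n-u-\ld^{-1}\sigma_1P_kF\|_{C^j}\le\ld^{j-2}G^C,
\end{equation}
where $\sigma_1$ is evaluated at $\theta=\ld\Phi$. In particular,
\begin{equation}\label{incr}
\|\rho_n-\rho\|_{C^j}+\|u_n-u\|_{C^j}\le\ld^{j-1}G^C,\qquad j=0,1.
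\end{equation}
We also have $\|\rho_n\|_{H^4}\le\ld^3G^C$. The last two bounds in \eqref{I1} now follow from \eqref{scales}. With $\mathfrak a=G\chi Ef'(\ld\Phi)$, estimate \eqref{lead} gives
\begin{equation}\label{grads}
\begin{aligned}
\na\rho_n&=\na\rho+\mathfrak a\,\hat k+O(\ld^{-1}G^C),\\
\na u_n&=\na u+\mathfrak a\,(P_kF)\otimes\hat k+O(\ld^{-1}G^C),\\
H_n&=H+\mathfrak a\,(F\cdot\hat k)\,\hat k\otimes\hat k+O(\ld^{-1}G^C).
\end{aligned}
\end{equation}
Where $F\cdot k\ge0$, the bounds $f'\ge-G^{-2}$ and $E\le C$ give $\mathfrak a\,F\cdot\hat k\ge-C/G$. Elsewhere, Lemma \ref{lemm:turn} and \eqref{scales} give $|\mathfrak a|\le CGe^{-1/(6\delta_{n-1})}\le1/G$. Hence
\[
H_n\ge H-C/G\ge-K+2^{-n}.
\]

\emph{Step 2: improving \eqref{boot}.} Subtracting the equations, we find
\[
\cL_n\eta_N=-\mathcal E_N+\cT\eta_N\cdot\na\eta_N.
\]
Let $N\ge N_0$ and $m\ge4$, and assume that $\ld_{n-1}$ is large in terms of $N$ and $m$. Then
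\[
\|\eta_N\|_{C^1}\le C\|\eta_{N_0}\|_{H^4}+\|\sigma^N-\sigma^{N_0}\|_{C^1}\le\ld^{-1},\qquad\|\na\rho_n\|_{L^\infty}\le G^C.
\]
By Step 1 we may apply \eqref{est:L2} to $\cL_n$. Using \eqref{resid}, we obtain
\[
\sup_t\|\eta_N\|_{L^2}\le\ld^{-N-1}G^{C_N}+\ld^{-1}G^C\sup_t\|\eta_N\|_{L^2},
\]
so that $\|\eta_N\|_{L^2}\le\ld^{-N}$. On the other hand, $\|\sigma^N\|_{H^{2m}}\le\ld^{2m-1}G^{C_{N,m}}\le\ld^{2m}$, and \eqref{pm} gives $\|\eta_N\|_{H^{2m}}\le\ld^{p_m}$. By interpolation,
\begin{equation}\label{rem}
\|\eta_N\|_{H^m}\le C_m\ld^{(p_m-N)/2}\le\ld^{-3}\qquad\text{if }N\ge\max\{N_0,p_m+7\}.
\end{equation}
We take $\ld_0$ so large that this applies with $(N,m)=(N_0,4)$ for every $n$. Then \eqref{rem} strictly improves \eqref{boot}. By continuity, $\rho_n$ exists on $[0,T]$, and \eqref{boot} and \eqref{I1} hold there. For any other fixed pair $(N,m)$, estimate \eqref{rem} holds on $[0,T]$ for all large $n$.

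\emph{Step 3: proof of \eqref{I2}.} The time derivative of $X_t^{-1}(x^n(t))$ is $(\na X_t^{-1})(u_n-u)$. By \eqref{poly} and \eqref{incr},
\begin{equation}\label{traj}
|X_t^{-1}(x^n(t))-x_*|+|x^n(t)-x^{n-1}(t)|\le\ld^{-1}G^C.
\end{equation}
In particular, $\chi(t,x^n(t))=1$. Since $k\cdot P_kF=0$, estimate \eqref{lead} gives
\[
\Big|\frac d{dt}\Phi(t,x^n(t))\Big|=|k\cdot(u_n-u)|\le\ld^{-2}G^C.
\]
As $\Phi(0,x_*)=0$, it follows from \eqref{profile} that $f'(\ld\Phi)=1+O(\ld^{-1}G^C)$ along $x^n$.

For $t\le2\tau_n$, the values of $E,\hat k,F$ at $(t,x^n(t))$ differ from $1,d_n,F(x_*)$ by at most $\ld_{n-1}^C\tau_n$. Here we used \eqref{poly}, \eqref{coeff}, \eqref{logE} and \eqref{traj}. Moreover, $|\na\rho|+|\na u|+|H|\le\ld_{n-1}^C$. By \eqref{grads}, the left-hand side of \eqref{I2} is therefore at most
\[
\ld_{n-1}^C(1+G\tau_n)\le\ld_{n-1}^{C}G^{1/5}\le G^{1/2}.
\]
This proves Proposition \ref{prop:ind}.

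\subsubsection{The limit $n\to\infty$}
By \eqref{incr} and interpolation,
\[
\sup_{[0,T]}\big(\|\rho_n-\rho_{n-1}\|_{C^\alpha}+\|u_n-u_{n-1}\|_{C^\alpha}\big)\le\ld_n^{\alpha-1}G_n^C.
\]
For each $\alpha<1$ the right-hand side is summable, and its sum tends to $0$ as $\ld_0\to\infty$. After increasing $\ld_0$, we conclude that $(\rho_n,u_n)$ converges, uniformly in $w$, to a symmetric pair $(\rho,u)$ satisfying (ii) and $\rho(0)=\rho^{\rm in}$. The support condition in (i) follows from (T1) and the last bound in \eqref{I1}. For fixed $n$, the $L^2$ estimate for the difference of two solutions of \eqref{S}, interpolated with the $H^4$ bound, shows that $w\mapsto\rho_n$ is continuous in the sense of (iv). Uniform convergence then gives (iv).

To prove smoothness, fix $m\ge4$ and $N=\max\{N_0,p_m+7\}$. Let $n$ be large and $t\ge\tau_{n-1}$, and write $\rho_n-\rho_{n-1}=\sigma^N+\eta_N$. Since $\bar\sigma_1=0$, the mean part of $\sigma^N$ is at most $\ld_n^{-2}G_n^{C_m}$ in $H^m$. The oscillating profiles belong to $\cD$, so by Lemma \ref{lemm:turn} they contribute at most $\ld_n^mG_n^{C_m}e^{-1/(6\delta_{n-1})}$. With \eqref{rem} and \eqref{scales}, we obtain
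\begin{equation}\label{smooth}
\sup_{\tau_{n-1}\le t\le T}\|\rho_n-\rho_{n-1}\|_{H^m}\le\ld_n^{-1}\qquad\text{for all large }n.
\end{equation}
As $\tau_n\downarrow0$, the sequence $\rho_n$ converges in $C([t_0,T];H^m)$ for all $t_0>0$ and all $m$. Hence $\rho$ solves \eqref{S} and satisfies (i), and its matrix $H$ obeys $H\ge-K$ on $(0,T]$.

It remains to prove (iii). By \eqref{traj}, $x^n$ converges uniformly to a trajectory $x$ of $u$ with $x(0)=x_*$, and $|x-x^n|\le\ld_{n+1}^{-1/2}$. Let $n$ be large and $t\in[\tau_n,2\tau_n]$. From \eqref{I2}, \eqref{smooth} and $\|\rho_n\|_{C^2}\le C\ld_n^4$, we get
\[
|\na\rho(t,x(t))|\ge G_n/2.
\]
Since $G_n\tau_n\to\infty$, the integral in (iii) diverges. Finally, the computation \eqref{logk} applies to the limit solution with $k=\na\rho$, for which $P_kF\cdot\na\rho=0$. Thus $D_t\log|\na\rho|\le2K$ along $x(t)$, and so
\[
|\na\rho(t,x(t))|\ge e^{-2K}G_n/2\qquad\text{for all }0<t\le\tau_n.
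\]
This completes the proof of Theorem \ref{theo:scalar}.\qed

\subsection{Proof of Theorem \ref{theo:cyl}}
From now on $F=(x_1,x_2,0)$ again. Pairs $(a,b)$ with $a\ne0$ and $b/a\in\mathbb Q$ are dense in $\Rr^2$. We may therefore assume that $\overline B=aR$ with $a\neq0$ and $h=b/a\in\mathbb Q$. For example, $e_3$ is the limit of the fields $h^{-1}R$ as $h\to\infty$.

Apply Theorem \ref{theo:scalar} in the setting (D1), with any orbit $\Gamma$ off the axis, $w=0$, $\alpha_0=\alpha$ and $\eps=\frac12$. For $\kappa\in(0,1)$, let $T_*=T/(a^2\kappa)$, $s(t)=T-a^2\kappa t$, and
\[
B(t)=a\sqrt{1+\kappa\rho(s(t))}\,R,\qquad u(t)=-a^2\kappa\,\cT\rho(s(t)),\qquad0\le t\le T_*.
\]
Since $F$ is a gradient, Lemma \ref{lemm:red} gives $\proj(B\cdot\na B)=u$. By \eqref{S}, the function $\rho(s(t))$ is transported by $u$, so the same lemma gives \eqref{MREa}. Thus $B$ solves \eqref{MRE}.

The orbit $\Gamma_t$ of $R$ through $x(s(t))$ is a closed magnetic line of $B(t)$, and $|\na\rho(s(t))|$ is constant on it. By Theorem \ref{theo:scalar} (i)--(iii) and the formula for $\curl B$ in Lemma \ref{lemm:red}, the solution blows up at time $T_*$ along $\Gamma$. Finally, $\rho(T)$ is a smooth function independent of $\kappa$. Hence, as $\kappa\to0$, we have $B(0)\to\overline B$ in every $C^m$, and $B(t)\to\overline B$ in $C^\alpha$ uniformly in $t\in[0,T_*]$.\qed

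\section{Blow-up of axisymmetric flows}\label{sec:3}
We now work in the setting (D2), where symmetric means axisymmetric. Near a circle $\Gamma$ about the axis, a symmetric divergence-free field can be written as
\begin{equation}\label{flux}
\overline B=gR+\na\psi\times\na\phi
\end{equation}
with $g$ and $\psi$ symmetric. It is tangent to $\Gamma$ exactly when $\na\psi=0$ on $\Gamma$, as happens on a magnetic axis. When $\psi$ is not constant, Lemma \ref{lemm:red} does not apply.

\begin{theo}\label{theo:axi}
Let $D$ be as in {\rm(D2)}, and let $\overline B\in C_c^\infty(D)$ be axisymmetric and divergence-free. Let $\Gamma\subset D$ be a circle about the axis on which $\overline B=cR$ for some $c\in\Rr$. For every neighborhood $\mathcal N$ of $\Gamma$, every $\alpha\in(0,1)$ and every $\eps>0$, there is an axisymmetric divergence-free field $B_0\in C_c^\infty(D)$ with
\[
B_0=\overline B\quad\text{outside }\mathcal N,\qquad\|B_0-\overline B\|_{C^\alpha}\le\eps,
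\]
whose solution of \eqref{MRE} blows up along $\Gamma$ at a time $T\le\eps$.
\end{theo}

\subsection{Local well-posedness with a drift}
\begin{lemm}\label{lemm:outer}
Let $B^o_0\in C_c^\infty(D)$ be divergence-free, and let $(L_m')$ be positive numbers. There are $T_0>0$ and numbers $(L_m)$ with the following property. If $T\le T_0$ and $v=\proj v\in C([0,T];H^\infty)$ satisfies $\|v\|_{H^m}\le L_m'$ for all $m$, then
\begin{equation}\label{outer}
\p_tB^o+u^o\cdot\na B^o=B^o\cdot\na u^o,\qquad u^o=\proj(B^o\cdot\na B^o)+v,\qquad B^o(0)=B^o_0
\end{equation}
has a unique solution $B^o\in C([0,T];H^\infty)$. It is divergence-free, compactly supported in $D$, and satisfies
\[
\|B^o\|_{H^m}+\|\proj(B^o\cdot\na B^o)\|_{H^m}\le L_m\qquad\forall m.
\]
On this set of drifts, $v\mapsto\proj(B^o\cdot\na B^o)$ is continuous for the norm of $C([0,T];L^2)$.
\end{lemm}
\begin{proof}
We follow the energy argument of \cite[Section 2]{BFV} and drop the superscript. Fix a compact set $Q\subset D$ containing the support of the datum in its interior. As long as $\supp B\subset Q$, we have
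\[
\proj(B\cdot\na B)=u'+\na q,
\]
where $u'$ is the Leray projection of $B\cdot\na B$ in $\Rr^3$, and $q$ is harmonic in $D$ with $\p_nq=-u'\cdot n$. If $D=\Rr^3$, then $q=0$. The kernel of the projection in $\Rr^3$ is smooth off the diagonal, so $\|\na q\|_{H^m(D)}\le C_m\|B\|_{L^2}^2$.

In the $H^m$ energy estimate, the only term with a derivative of order $m+1$ on $u'$ is
\[
\int\p^\beta B\cdot(B\cdot\na\p^\beta u')=-\|\p^\beta u'\|_{L^2(\Rr^3)}^2+\int\p^\beta u'\cdot[\p^\beta,B\cdot\na]B.
\]
The standard commutator estimates and the bound $\|\na u'\|_{L^\infty}\le C\|B\|_{H^4}^2$ therefore give
\[
\frac d{dt}\|B\|_{H^m}^2+\|u'\|_{H^m(\Rr^3)}^2\le C_m\big(1+\|B\|_{H^4}^2\big)\|B\|_{H^m}^2,\qquad m\ge4,
\]
with $C_m$ depending also on $Q$ and $(L_j')$. The case $m=4$ gives a time $T_0$ on which $\|B\|_{H^4}$ and $\|u\|_{L^\infty}$ are bounded and the support stays in $Q$. The cases $m>4$ then give the other bounds.

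To construct the solution, replace $u'$ in the velocity by $\mathcal J^2u'$, where $\mathcal J$ is convolution with an even mollifier. The velocity is then a smoothing function of $B$, and the problem is solved by iteration along characteristics. The same estimate holds with $\mathcal Ju'$ on the left-hand side, so we can remove the mollifier by compactness. Uniqueness and continuity follow from Lemma \ref{lemm:unique} and interpolation with the uniform bounds.
\end{proof}

\subsection{Proof of Theorem \ref{theo:axi}}
Let $U_\ell$ be the set of points at distance less than $\ell$ from $\Gamma$. We take $\ell$ so small that $\overline{U_{4\ell}}$ lies in $\mathcal N\cap D$ and misses the axis.

\subsubsection{Preparing the datum}
If $c=0$, we first add to $\overline B$ a small field $g_0R$, where $g_0\in C_c^\infty(\mathcal N\cap D)$ is symmetric and positive on $\Gamma$. Since \eqref{MRE} is invariant under $B\mapsto-B$, we may then assume $c>0$.

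In \eqref{flux}, normalize $\psi$ to vanish on $\Gamma$. Then $g-c$ vanishes on $\Gamma$ and $\psi$ vanishes there to second order. Let $\zeta_\ell$ be a symmetric cutoff at scale $\ell$, equal to $1$ on $U_{3\ell}$ and supported in $U_{4\ell}$. The field
\[
B^o_0=\overline B-\zeta_\ell(g-c)R-\na(\zeta_\ell\psi)\times\na\phi
\]
is symmetric and divergence-free, and equals $cR$ on $U_{3\ell}$. Moreover, $\|B^o_0-\overline B\|_{C^\alpha}\le C\ell^{1-\alpha}$ with $C$ independent of $\ell$. We fix $\ell$ so that this is at most $\eps/2$.

\subsubsection{Coupling the core to the exterior}
For $T>0$ and $0<\eps'\le\min\{1,c^2/2\}$, let $\mathcal K$ be the set of symmetric $\sigma\in C([0,T];C^0)$ supported in $\overline{U_\ell}$ with $|\sigma|\le\eps'$. This set is closed and convex. Let $\mu$ be a radial mollifier supported in the ball of radius $\ell/2$, and define
\[
v[\sigma]=-\proj\big(\mu*(\sigma F)\big),\qquad\sigma\in\mathcal K.
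\]
These fields are symmetric and satisfy bounds $\|v[\sigma]\|_{H^m}\le L_m'$ independent of $\sigma$, $T$ and $\eps'$. We claim that
\begin{equation}\label{newton}
v[\sigma]=-\proj(\sigma F)\quad\text{outside }\overline{U_{3\ell/2}}.
\end{equation}
Indeed, by Newton's theorem the Dirac mass minus $\mu$ equals $\Delta\Psi$, with $\Psi$ supported in the closed ball of radius $\ell/2$. The field $V=\Psi*(\sigma F)\in H^2$ is supported in $\overline{U_{3\ell/2}}$, and
\[
\proj\big(\sigma F-\mu*(\sigma F)\big)=\proj\Delta V=-\curl\curl V.
\]
This proves \eqref{newton}.

For $T\le T_0$, let $B^o$ be the solution of \eqref{outer} with $v=v[\sigma]$. It is symmetric by uniqueness. Hence $u^o$ commutes with $R$, and $B^o-cR$ is also transported by $u^o$ as a vector field. Since $u^o$ is bounded independently of $\sigma$, for small $T$ we have
\begin{equation}\label{flat}
B^o=cR\quad\text{on }[0,T]\times U_{2\ell}.
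\end{equation}
The drift
\[
w(t)=-\proj(B^o\cdot\na B^o)(T-t)
\]
is admissible for the numbers $(L_m)$ of Lemma \ref{lemm:outer}, which do not depend on $\sigma$, $T$ or $\eps'$. We fix $T\le\min\{T_0,T_1,\eps\}$ for which \eqref{flat} holds. We apply Theorem \ref{theo:scalar} with $U=U_\ell$, $\alpha_0=\alpha$ and $\eps'$ in place of $\eps$, and set
\[
(\mathcal S\sigma)(t)=\rho[w](T-t).
\]
Then $\mathcal S$ maps $\mathcal K$ into itself, and it is continuous by Lemma \ref{lemm:outer} and Theorem \ref{theo:scalar} (iv). The functions $\rho[w]$ are uniformly H\"older continuous in $x$, and $\p_t\rho=-\dv(\rho u)$ with $\rho u$ uniformly bounded. Mollifying in $x$ shows that they are equicontinuous in $t$ as well. Thus $\mathcal S(\mathcal K)$ is precompact, and Schauder's theorem gives a fixed point $\sigma$. It belongs to $C([0,T);H^\infty)$ and satisfies
\begin{equation}\label{fixed}
\p_t\sigma+u\cdot\na\sigma=0,\qquad u=\proj(B^o\cdot\na B^o-\sigma F),\qquad\sigma(T)=\rho^{\rm in}.
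\end{equation}

\subsubsection{Conclusion}
With $u$ as in \eqref{fixed}, define
\[
B=B^o+\big(\sqrt{c^2+\sigma}-c\big)R.
\]
This field is divergence-free and compactly supported in $D$. On $U_{2\ell}$ we have $B=\sqrt{c^2+\sigma}\,R$ by \eqref{flat}. There Lemma \ref{lemm:red} and \eqref{fixed} give \eqref{MREa}, together with
\[
B\cdot\na B=B^o\cdot\na B^o-\sigma F.
\]
Outside $\overline{U_{3\ell/2}}$ we have $B=B^o$, and $u=u^o$ by \eqref{newton}, so both identities hold there too. Hence $u=\proj(B\cdot\na B)$, and $B$ solves \eqref{MRE} on $[0,T)$.

The field $B^o$ is smooth up to time $T$. As in the proof of Theorem \ref{theo:cyl}, Theorem \ref{theo:scalar} (i)--(iii) and Lemma \ref{lemm:red} show that $B$ blows up at time $T$ along $\Gamma$. The datum $B_0=B(0)$ is smooth and equals $\overline B$ outside $\mathcal N$. It satisfies $\|B_0-B^o_0\|_{C^\alpha}\le C\eps'$, and choosing $\eps'$ small completes the proof.\qed

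\subsection{Examples}
\begin{exam}
Take $\overline B=0$. If $B(t)$ solves \eqref{MRE}, so does $\kappa B(\kappa^2t)$. Hence in $\Rr^3$, in a ball, and in every smooth solid torus of revolution, there are blow-up data that are arbitrarily small in $C^\infty$ and supported in an arbitrarily thin ring. No smallness condition in a Sobolev norm guarantees global regularity.
\end{exam}

\begin{exam}
Let $\overline B$ be given by \eqref{flux}, where $g,\psi\in C_c^\infty(D)$ are symmetric, nonnegative and supported off the axis. Suppose that $\psi$ has a positive maximum on $\Gamma$, nondegenerate in the meridional plane, and that $g>0$ on $\Gamma$. Then $\Gamma$ is a magnetic axis surrounded by nested invariant tori, and the helicity $2\int_Dg\psi$ is positive. For $\mathcal N$ and $\eps$ small, the datum of Theorem \ref{theo:axi} has positive helicity and retains every magnetic line of $\overline B$ that avoids $\mathcal N$, knotted or not. Its helicity bounds the energy from below, as Moffatt's program requires, but the smooth evolution ends in finite time.
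\end{exam}

\end{document}
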